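# Aschbacher's simple connectivity conjecture and Quillen's Cohen–Macaulay problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let an elementary abelian $p$-group $A$ of rank $r$ act on a finite $p'$-group $N$. Quillen proved that $\mathcal A_p(N\rtimes A)$ is Cohen–Macaulay when $N$ is solvable, and asked whether solvability is needed. We prove that this complex is Cohen–Macaulay over $\mathbb Q$ for every $N$. We prove that it is homotopy Cohen–Macaulay whenever no field automorphisms of simple groups are involved. We also prove that it is always simply connected for $r\ge3$, which settles a conjecture of Aschbacher from 1993.

## 1. Introduction

For a finite group $G$, let $\mathcal A_p(G)$ be the poset of nontrivial elementary abelian $p$-subgroups, identified with its order complex. Throughout, $A$ is an elementary abelian $p$-group of rank $r=m(A)$ acting on a finite $p'$-group $N$, and
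$$X(A,N)=\mathcal A_p(N\rtimes A).$$
This complex has dimension $r-1$. Such complexes are the fibres of $\mathcal A_p(G)\to\mathcal A_p(G/O_{p'}(G))$, so they control the effect of normal $p'$-subgroups on all $p$-subgroup complexes.

### Previous results

**Quillen's theorem** [Q, Theorem 11.2]. *If $N$ is solvable, then $X(A,N)$ is homotopy Cohen–Macaulay. In particular it is $(r-2)$-connected.*

Quillen asked whether solvability can be dropped [Q, §12]; see also [Ma, §1]. The first nontrivial case is simple connectivity.

**Aschbacher's conjecture** [As]. *If $r\geq 3$ and $N$ is the direct product of the $A$-conjugates of a simple group $L$, then $X(A,N)$ is simply connected.*

Aschbacher proved this when $L$ is alternating, of Lie rank at least $2$, a Mathieu group or $L_2(2^n)$. The Lyons group was treated by Aschbacher and Segev, and many groups of Lie rank $1$ by Segev [Se]; see [MP, §4] for this history. Minian and Piterman [MP] reduced the conjecture to $r=3$. Both Aschbacher's criteria for simple connectivity of $\mathcal A_p(G)$ and the main theorem of [MP] assume it.

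Work on Quillen's better-known conjecture concerns the *non-vanishing* of homology. For example, $\tilde H_{r-1}(X(A,N))\neq0$ for faithful actions (Alperin; see [DR]), and a proof of that conjecture in general is announced in [OA]. The problem here is *vanishing* below the top degree, and we do not use those results.

### New results

**Theorem A.** *For every $N$, the complex $X(A,N)$ is $(\lceil 3r/4\rceil-2)$-connected. In particular it is simply connected for $r\ge3$, and Aschbacher's conjecture is true.*

**Theorem B.** *For every $N$, the complex $X(A,N)$ is Cohen–Macaulay over $\mathbb Q$. In particular $\tilde H_i(X(A,N);\mathbb Q)=0$ for $i\neq r-1$.*

Call the action *untwisted* if $N$ has an $A$-invariant subnormal series in which each factor is either solvable or $A$-isomorphic to $L^\Omega$. Here $L$ is nonabelian simple, $\Omega$ is a finite $A$-set, and $A$ only permutes coordinates. This includes all permutational wreath products. It also includes every action on $N$, provided $p\nmid|\mathrm{Out}(L)|$ for each nonabelian composition factor $L$.

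**Theorem C.** *If the action is untwisted, then $X(A,N)$ is homotopy Cohen–Macaulay. In particular it is homotopy equivalent to a wedge of $(r-1)$-spheres.*

Theorem A removes the conjectural hypothesis from [As, Theorems 1 and 2] and from [MP, Theorem 5.1 and Corollary 1.1]. The latter results now read as follows.

**Corollary D.** *Let $\mathcal A_p(G)$ be connected and put $S_G=\Omega_1(G)/O_{p'}(\Omega_1(G))$, where $\Omega_1(G)$ is generated by the elements of order $p$. Then $\pi_1(\mathcal A_p(G))$ is the free product of $\pi_1(\mathcal A_p(S_G))$ and a free group. It is free if $S_G$ is not almost simple. In particular it is free if $G$ is $p$-solvable.*

Theorem B removes solvability from the rational form of the Pulkus–Welker decomposition [PW]. Write $\tilde b_n$ for reduced rational Betti numbers, with $\tilde b_{-1}(\emptyset)=1$.

**Corollary E.** *Let $N$ be any normal $p'$-subgroup of a finite group $G$, and let $Y=\mathcal A_p(G/N)$. For $y\in Y$ choose $E\in\mathcal A_p(G)$ with image $y$, and put*
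$$b(y)=\sum_{B\le E}(-1)^{m(E)-m(B)}\,p^{\binom{m(B)}2}\,|N:C_N(B)|.$$
*Then*
$$\tilde b_n(\mathcal A_p(G))=\tilde b_n(Y)+\sum_{y\in Y}b(y)\,\tilde b_{n-m(y)}(Y_{>y}).$$

**What is not proved.** The homotopy form of Quillen's problem remains open when field automorphisms occur and $r\ge4$. By Lemma 2.1 it reduces to the case where $N$ is a minimal normal subgroup of $NA$. In that case we show that $X(A,N)$ is $(r-3)$-connected (Proposition 4.3), and Theorem B then shows that $\pi_{r-2}$ is finite. We do not show that this finite group vanishes.

Section 3 treats rank three by an amalgam computation. Section 4 proves Theorems C and A. Its key point is that an element supported in one coordinate of a wreath product generates a solvable group with *every* $p$-subgroup. Sections 5 and 6 prove Theorem B by establishing a spectral gap for coprime actions and applying Garland's method.

## 2. Preliminaries

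We use three standard facts on coprime action [KS, Chapter 8].

- **(C1)** If $N_1\trianglelefteq N$ is $A$-invariant, then $C_{N/N_1}(A)=C_N(A)N_1/N_1$.
- **(C2)** $N$ is generated by its $A$-invariant Sylow subgroups.
- **(C3)** If $r\ge2$, then $N=\langle C_N(D):D\le A,\ |D|=p\rangle$.

The classification of finite simple groups enters only through the following fact; see [GLS, Theorems 2.5.12 and 7.1.2] and the order formulas. Theorem C does not use it.

- **(F)** Let $L$ be a nonabelian simple $p'$-group with an automorphism $\sigma$ of order $p$. Then $p$ is odd and $L$ is of Lie type. The Sylow $p$-subgroups of $\mathrm{Aut}(L)$ are cyclic and conjugate to groups of field automorphisms. In particular $C_L(\sigma)\ne1$. If $p=3$, then $L$ is a Suzuki group.

Every space is $(-2)$-connected, and $(-1)$-connected means nonempty. The join of an $i$-connected and a $j$-connected complex is $(i+j+2)$-connected.

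Let $X=X(A,N)$. Each $E\in X$ is $N$-conjugate to its image $B\le A$, and the stabilizer of $B$ in $N$ is $C_N(B)$. Since $C_{NA}(B)=C_N(B)A$,
$$X_{>E}\cong X(A/B,C_N(B)). \tag{1}$$
Links of simplices are joins of such a poset with Tits buildings. So $X$ is homotopy Cohen–Macaulay once $X(A/B,C_N(B))$ is $(r-m(B)-2)$-connected for all $B\le A$. The analogous statement holds over $\mathbb Q$. If the action is not faithful, then $O_p(NA)\neq1$ and $X$ is contractible [Q, Proposition 2.4].

The cone $\mathcal A_p(A)$ is a strict fundamental domain for $N$ on $X$. Let
$$\psi:\Gamma=\operatorname*{colim}_{1\ne B\le A}C_N(B)\longrightarrow N$$
be the natural homomorphism. By Tits' lemma [BH, II.12.20], $X$ is connected if and only if $\psi$ is onto, and simply connected if and only if $\psi$ is an isomorphism. By (C3), $X$ is therefore connected when $r\ge2$.

The next two lemmas are standard forms of Quillen's fibre arguments.

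**Lemma 2.1.** *Let $N_1\trianglelefteq N$ be $A$-invariant. Suppose $X(B,N_1)*X(A/B,C_{N/N_1}(B))$ is $k$-connected for every $B\le A$, including $B=1$. Then $X(A,N)$ is $k$-connected.*

*Proof.* Let $f:X\to Y=X(A,N/N_1)$ be the quotient map. Order $X\sqcup Y$ by adding the relations $x<y$ whenever $f(x)\le y$. This poset deformation retracts to $Y$, which is $k$-connected by the case $B=1$.

Build it from $X$ by adding the elements of $Y$ in order of decreasing rank. Adding a conjugate $y$ of $B$ cones off $f^{-1}(Y_{\le y})*Y_{>y}$, which is the join in the statement. So each step is a $(k+1)$-connected inclusion. ∎

**Lemma 2.2.** *Let $r\geq2$ and let $H<A$ have index $p$. Suppose $X(H,N)$ is $k$-connected, and $X(A/D,C_N(D))$ is $(k-1)$-connected for every complement $D$ of $H$. Then $X(A,N)$ is $k$-connected. The same holds for rational acyclicity.*

*Proof.* The subposet $\{E:E\cap NH\ne1\}$ deformation retracts to $X(H,N)$ by $E\mapsto E\cap NH$. The remaining elements are the conjugates of the complements $D$. They are minimal, so adding them cones off the posets (1). ∎

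Call the action *basic* if $N$ is a direct product of nonabelian simple groups permuted transitively by $A$. Suppose a basic action is faithful. Let $L$ be one factor, put $Z=N_A(L)$, and write $A=Z\times V$. Identifying the factors by means of $V$ gives
$$N=L^V, \tag{2}$$
where $V$ translates coordinates and $Z\le\mathrm{Aut}(L)$ acts in the same way on each coordinate. By (F), $|Z|\le p$.

For $x\in L$ and $S\subseteq V$, let $x_S\in L^V$ be the function equal to $x$ on $S$ and to $1$ elsewhere. Write $L_S=\{x_S:x\in L\}$, and abbreviate $\{a\}$ to $a$.

## 3. Rank three

**Proposition 3.1.** *Let a group $Z$ of order $p$ act on a perfect finite $p'$-group $L$. Suppose the normal closure of $L^0=C_L(Z)$ is $L$. Let $V=\mathbb F_p^2$, $A=Z\times V$ and $N=L^V$. Then $X(A,N)$ is simply connected.*

*Proof.* We must show that $\psi:\Gamma\to N$ is injective.

Call an $A$-invariant subgroup $Q\le N$ *admissible* if $X(A,Q)$ is simply connected. Solvable $A$-invariant subgroups are admissible by Quillen's theorem. So are the groups $C_N(B)$ with $B\neq1$.

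An admissible $Q$ is the colimit of the groups $C_Q(B)$, so its inclusion in $N$ lifts canonically to a homomorphism $Q\to\Gamma$. The lifts of two admissible subgroups agree on their intersection, by (C3). Thus every element $g$ of an admissible subgroup has a well-defined lift $\hat g\in\Gamma$, and lifting is multiplicative on each admissible subgroup.

"Line" means affine line in $V$. If $a\neq b$ lie on the line $\ell_0$, then
$$p\,\mathbf 1_a=\sum_{\ell\ni a,\ \ell\ne\ell_0}\mathbf 1_\ell\;-\sum_{\ell\parallel\ell_0,\ \ell\neq\ell_0}\mathbf 1_\ell .$$
None of these lines contains $b$. Hence, for any element $x$ of order prime to $p$,
$$x_a\in\langle x_\ell : b\notin\ell\rangle. \tag{3}$$

If $\ell$ has direction $D\le V$, then $L_\ell$ and $L_V$ lie in $C_N(D)$, so they lift to subgroups $\hat L_\ell$ and $\hat L_V$. By (C3) applied to $V$, each $C_N(B)$ is generated by its intersections with these groups $C_N(D)$. Therefore the groups $\hat L_\ell$ generate $\Gamma$.

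**Step 1.** *If $y\in L^0$ and $a\notin\ell$, then $\hat y_a$ centralizes $\hat L_\ell$.*

Let $Q$ be a $Z$-invariant Sylow subgroup of $L$, and let $x\in Q$. The group $Q^V$ is admissible.

Take a line $m$ with direction $D$ and a point $b\notin m$. Let $m'$ be the parallel line through $b$. The rank two group $Z\times D$ acts on the group $Q^{m'}$ of $Q$-valued functions supported on $m'$. By (C3), $Q^{m'}$ is generated by elements $h$ that are each fixed by some subgroup $1\neq B\le Z\times D$.

For such an $h$, both $h$ and $y_m$ lie in $C_N(B)$, and they commute because their supports are disjoint. So $[\hat h,\hat y_m]=1$. Since $x_b\in Q^{m'}$, we get
$$[\hat x_b,\hat y_m]=1\qquad\text{whenever } b\notin m.$$

Now apply (3) to $y$ inside the admissible group $(L^0)^V=C_N(Z)$. It gives $[\hat x_b,\hat y_a]=1$ for all $b\ne a$. Hence $\hat y_a$ commutes with $\hat x_\ell=\prod_{b\in\ell}\hat x_b$. By (C2), such elements $x$ generate $L$.

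**Step 2.** *$\Gamma$ is the product of the pairwise commuting subgroups*
$$\Gamma_a=\langle(\hat y_a)^{\hat g_V}:y\in L^0,\ g\in L\rangle,\qquad a\in V.$$

The group $\hat L_V$ normalizes each $\hat L_\ell$. So Step 1 gives $[\Gamma_a,\hat L_\ell]=1$ for $a\notin\ell$. For $b\neq a$, (3) gives $\Gamma_b\le\langle\hat L_\ell:a\notin\ell\rangle$. Hence $[\Gamma_a,\Gamma_b]=1$.

If $x=y^g$ with $y\in L^0$, and $S$ is a line or all of $V$, then
$$\hat x_S=\prod_{b\in S}(\hat y_b)^{\hat g_V}. \tag{4}$$
These elements $x$ generate $L$. So the product of the $\Gamma_a$ contains every $\hat L_\ell$, and it equals $\Gamma$.

**Step 3.** *$\ker\psi$ is central.*

We have $\psi(\Gamma_a)=L_a$, and $\hat L_V$ normalizes $\Gamma_a$. Consider two actions of $\Gamma_a$ on itself. In the first, $\gamma$ acts by conjugation. In the second, $\gamma$ acts as conjugation by $\hat x_V$, where $\psi(\gamma)=x_a$.

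By (4) and Step 2, the two actions agree on the generators of $\Gamma_a$, so they are equal. Thus $\Gamma_a\cap\ker\psi$ is central in $\Gamma_a$, and hence in $\Gamma$. By Step 2, $\ker\psi$ is the product of these subgroups.

**Step 4.** *$\ker\psi=1$.*

Let $\tilde L\to L$, $x\mapsto\bar x$, be the universal central extension. Its kernel $J$ is the Schur multiplier of $L$, which is a $p'$-group. The universal central extension of $N$ is $\tilde L^V$. Since $\Gamma$ is generated by copies of $L$, it is perfect. So there is a surjection $\eta:\tilde L^V\to\Gamma$ over $N$, and $\ker\psi=\eta(J^V)$.

For each line $\ell$, the homomorphisms $x\mapsto\eta(x_\ell)$ and $x\mapsto\widehat{\bar x_\ell}$ from $\tilde L$ to $\Gamma$ agree modulo the centre. They are equal because $\tilde L$ is perfect. Hence $\eta(z_\ell)=1$ for all $z\in J$ and all lines $\ell$. By (3), $\eta(J^V)=1$. ∎

**Corollary 3.2.** *For a basic action of rank $3$, the complex $X(A,N)$ is simply connected.*

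*Proof.* We may assume the action is faithful, and use (2). If $Z\neq 1$, then $|Z|=p$ and $C_L(Z)\neq1$ by (F). Since $L$ is simple, Proposition 3.1 applies.

If $Z=1$, write $A=Z'\times V'$ with $|Z'|=p$, so that $N=(L^{Z'})^{V'}$. The fixed subgroup of $Z'$ in $L^{Z'}$ is the diagonal, which lies in no proper normal subgroup. So Proposition 3.1 applies to $L^{Z'}$. This case does not use (F). ∎

## 4. Higher connectivity

In the next two lemmas $L$ is any finite $p'$-group, $N=L^A$, and $X=X(A,N)=\mathcal A_p(L\wr A)$. Let $X_{\ge2}$ be the subposet of subgroups of rank at least $2$.

**Lemma 4.1.** *$N$ acts trivially on the image of $H_*(X_{\ge2};\mathbb Z)\to H_*(X;\mathbb Z)$.*

*Proof.* It suffices to treat an element $g=x_a$ supported in one coordinate. Every $E\in X$ permutes the coordinates freely. So the elements $g^e$, $e\in E$, are supported in distinct coordinates. They therefore generate an abelian $E$-invariant $p'$-group $K_E$.

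By Quillen's theorem, $\mathcal A_p(K_EE)$ is $(m(E)-2)$-connected. These subcomplexes of $X$ increase with $E$.

To a simplex $s=(E_0<\dots<E_d)$ of $X_{\ge2}$ assign the subcomplex $\mathcal A_p(K_{E_d}E_d)$. It contains both $s$ and $s^g$. It is $d$-connected, because $d\le m(E_d)-2$.

The carrier lemma [Bj, Lemma 10.1] says that two maps are homotopic if they are carried by a common monotone assignment of $d$-connected subspaces to $d$-simplices. So the inclusion $X_{\ge2}\to X$ is homotopic to its composite with conjugation by $g$. ∎

For a field $k$, let $\tilde H^*_N(X;k)$ be the hypercohomology of $N$ with coefficients in the augmented cochain complex of $X$.

**Lemma 4.2.** *If $k$ is algebraically closed, then $\tilde H_N^n(X;k)=0$ for $n\le r-2$.*

*Proof.* Let $\mathcal F$ be a covariant functor from the poset of all subgroups of $A$ to $k$-vector spaces. Define a cochain complex by
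$$C^{-1}(\mathcal F)=\mathcal F(1),\qquad C^i(\mathcal F)=\bigoplus_{1\neq B_0<\dots<B_i}\mathcal F(B_i),$$
with the usual differential. This construction is exact in $\mathcal F$. Call $\mathcal F$ *acyclic* if $C^*(\mathcal F)$ is exact.

Put $\mathcal F^j(B)=H^j(C_N(B);k)$, with the restriction maps. Shapiro's lemma gives the isotropy spectral sequence
$$E_1^{i,j}=C^i(\mathcal F^j)\Longrightarrow\tilde H_N^{i+j}(X;k),\qquad i\ge-1.$$
It therefore suffices to show that $\mathcal F^j$ is acyclic for $j<r$.

The constant functor is acyclic because $\mathcal A_p(A)$ is a cone. This settles the case $\operatorname{char}k=p$, so assume $\operatorname{char}k\ne p$.

Let $s<r$, and let $P_s(B)=k[(A/B)^s]$. Decompose $P_s$ under the characters $(\chi_1,\dots,\chi_s)$ of $A^s$. Each summand is the functor equal to $k$ on the subgroups of $K=\bigcap\ker\chi_i$ and to $0$ elsewhere. Since $s<r$, we have $K\neq1$. The complex of this summand is the augmented cochain complex of the cone $\mathcal A_p(K)$. So $P_s$ is acyclic.

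Let $I_s$ be the quotient of $P_s$ by the span of the tuples with a repeated entry. Filter $P_s$ by the number of distinct entries. The top quotient is $I_s$, and the other quotients are direct sums of functors $I_t$ with $t<s$. By induction, $I_s$ is acyclic for $s<r$. The complex $C^*(I_s)$ is then a bounded exact complex of free $kS_s$-modules, so it is contractible over $kS_s$.

Finally, write $R=H^*(L;k)=k\oplus R^+$. Since $C_N(B)=L^{A/B}$, we have $\mathcal F^*(B)=R^{\otimes A/B}$. The restriction maps multiply tensor factors along the fibres of $A/B\to A/B'$. Filter $\mathcal F^j$ by the number $s$ of tensor factors lying in $R^+$. The quotients are
$$\big((R^+)^{\otimes s}\big)^j\otimes_{kS_s}I_s,\qquad 0\le s\le j,$$
where $S_s$ acts with the Koszul signs. They are acyclic when $j<r$. ∎

### Proof of Theorem C

Untwistedness passes from $(A,N)$ to $(B,N)$ for $B\le A$. It also passes to $(A/B,C_N(B))$, by (C1) and the equality $C_{L^\Omega}(B)=L^{\Omega/B}$. So it suffices to prove that $X=X(A,N)$ is $(r-2)$-connected.

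We use induction on $r$ and then on $|N|$. The cases $r\le2$ were noted in Section 2. Refine the series so that each $\Omega$ is transitive. If the series has more than one nontrivial factor, apply Lemma 2.1 and induction. Solvable groups and nonfaithful actions have been dealt with. So we may assume $N=L^A$. By Corollary 3.2 we may also assume $r\ge4$.

By induction and Lemma 2.2, $X$ is $(r-3)$-connected, and in particular simply connected. By the Hurewicz theorem it remains to show that $\pi=H_{r-2}(X;\mathbb Z)$ vanishes.

By (1) and induction,
$$H_{r-2}(X,X_{\ge2})=\bigoplus_{E\in X,\ |E|=p}\tilde H_{r-3}(X_{>E})=0 .$$
So $H_{r-2}(X_{\geq2})\to\pi$ is onto, and Lemma 4.1 shows that $N$ acts trivially on $\pi$. Since $X$ is $(r-3)$-connected, Lemma 4.2 gives
$$\operatorname{Hom}(\pi,k)=\operatorname{Hom}(\pi,k)^N=\tilde H^{r-2}_N(X;k)=0$$
for every algebraically closed field $k$. As $\pi$ is finitely generated, $\pi=0$. ∎

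**Proposition 4.3.** *For every basic action, $X(A,N)$ is $(r-3)$-connected.*

*Proof.* We use induction on $r$. We may assume that $r\geq3$, that the action is faithful, and, by Theorem C, that $|Z|=p$ in (2). We apply Lemma 2.2 with $H=V$. The complex $X(V,N)$ is $(r-3)$-connected by Theorem C.

Let $D$ be a complement of $V$. If $D=Z$, the action of $A/D$ on $C_N(D)=C_L(Z)^V$ is untwisted. Otherwise $D$ permutes the simple factors freely. Then $C_N(D)$ is a product of copies of $L$, one for each $D$-orbit, and the action of $A/D$ is basic. In both cases $X(A/D,C_N(D))$ is $(r-4)$-connected. ∎

### Proof of Theorem A

We use induction on $|N|$. The function $\varphi(r)=\lceil3r/4\rceil$ satisfies $\varphi(i)+\varphi(r-i)\ge\varphi(r)$. By Lemma 2.1, we may therefore assume that $N$ has no proper nontrivial $A$-invariant normal subgroup.

If $N$ is abelian, Quillen's theorem applies. Otherwise the action is basic. For $r\le3$ we have $\varphi(r)=r$, and the claim follows from Section 2 and Corollary 3.2. For $r\ge4$ we have $\varphi(r)\le r-1$, and it follows from Proposition 4.3. ∎

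## 5. A spectral gap for coprime actions

For a subgroup $K$ acting unitarily, let $e_K=|K|^{-1}\sum_{g\in K}g$ be the orthogonal projection onto the $K$-fixed vectors. The following is a quantitative form of (C3).

**Theorem 5.1.** *Let $r=2$, and let $M$ be a finite-dimensional unitary representation of $N$ with $M^N=0$. Then on $M$,*
$$\Big\|\sum_{D\le A,\ |D|=p}e_{C_N(D)}\Big\|\le p .$$

The sum has $p+1$ terms. We first record the structure of groups of Lie type that the proof needs.

**Lemma 5.2.** *Let $L$ and $\sigma$ be as in (F). There are $\sigma$-invariant subgroups $U$ and $T\le N_L(U)$, and a series $U=U_0>\dots>U_h=1$ of $\sigma$-invariant normal subgroups of $UT$, with the following properties.*

1. *$U$ is a Sylow subgroup for the defining characteristic, and two conjugates of $U$ generate $L$.*
2. *Each $U_k/U_{k+1}$ can be identified with the additive group of a finite field $\mathbb F$, depending on $k$, on which $\sigma$ acts as a field automorphism of order $p$.*
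3. *$T$ acts on this factor by multiplication through a homomorphism $\alpha:T\to\mathbb F^\times$. Moreover $\alpha(T)\mathbb F_0^\times=\mathbb F^\times$, where $\mathbb F_0$ is the fixed field of $\sigma$.*

*Proof.* We use the standard theory of Steinberg endomorphisms [GLS, Chapter 2], [MT]. By (F), we may write $L=\mathbf G^F/Z(\mathbf G^F)$, where $\mathbf G$ is simple and simply connected, $F=\phi^p$, and $\phi$ is a Steinberg endomorphism inducing a generator of $\langle\sigma\rangle$. For twisted groups this uses that $p$ is prime to the order of the twist. We may assume that $\phi$ induces $\sigma$.

Choose a $\phi$-stable maximal torus $\mathbf T$ in a $\phi$-stable Borel subgroup $\mathbf{UT}$. Let $U$ and $T$ be the images of $\mathbf U^F$ and $\mathbf T^F$ in $L$. The group $L$ is generated by $U$ and the opposite unipotent subgroup, which gives property 1.

The map $\phi$ permutes the positive root subgroups. An orbit $\omega$ consists of one root, two roots, or three orthogonal roots in type ${}^3D_4$. Its size $n$ is prime to $p$, so $\omega$ is also an $F$-orbit.

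Each term of the lower central series of $\mathbf U$ is the product of the root subgroups it contains. Refine this series by adding one orbit at a time. We obtain closed connected $\phi$-stable normal subgroups of $\mathbf{UT}$ whose successive quotients are the products $\prod_{\beta\in\omega}\mathbf U_\beta$. Let the $U_k$ be their groups of $F$-fixed points.

Fix $\alpha\in\omega$, and parametrize $\mathbf U_\alpha$ so that $\phi^n$ acts as $u\mapsto u^q$. By the Lang–Steinberg theorem, the corresponding factor $U_k/U_{k+1}$ is
$$\Big(\prod_{\beta\in\omega}\mathbf U_\beta\Big)^F\cong\mathbf U_\alpha^{F^n}=\mathbb F_{q^p}.$$
Since $\sigma$ is a power of $\sigma^n$, property 2 holds, with $\mathbb F_0=\mathbb F_q$. The group $T$ acts through the root $\alpha$.

Let $\mathbf S\le\mathbf T$ be the $\phi$-stable subtorus generated by the coroots of $\omega$. The determinant of $(\langle\beta,\gamma^\vee\rangle)_{\beta,\gamma\in\omega}$ lies in $\{1,2,3,4,8\}$. Hence $t\mapsto(\beta(t))_{\beta\in\omega}$ maps $\mathbf S$ onto $\mathbb G_m^\omega$, and its kernel $K$ is a finite $\{2,3\}$-group.

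On $\mathbf S/K$ the map $F$ permutes these coordinates cyclically, up to Frobenius powers. So $\alpha$ identifies $(\mathbf S/K)^F$ with $\mathbb F_{q^p}^\times$. The cokernel of $\mathbf S^F\to(\mathbf S/K)^F$ embeds in $K/(F-1)K$. Thus $|\mathbb F^\times:\alpha(T)|$ has no prime divisor other than $2$ and $3$.

On the other hand, $|\mathbb F^\times:\mathbb F_0^\times|=1+q+\dots+q^{p-1}$ is odd. It is divisible by $3$ only if $p=3$ and $q\equiv1\pmod 3$. This does not happen, because for Suzuki groups $q$ is an odd power of $2$. The two indices are therefore coprime, which proves property 3. ∎

### Proof of Theorem 5.1

If $e_1,\dots,e_n$ are orthogonal projections with $\|e_ie_j\|\le\gamma$ for $i\ne j$, then
$$\Big\|\sum e_i\Big\|\le1+(n-1)\gamma. \tag{5}$$
Indeed, $\sum e_i=\Sigma\Sigma^*$, where $\Sigma:\bigoplus\operatorname{im}e_i\to M$ is the summation map, and $\|\sum v_i\|^2\le(1+(n-1)\gamma)\sum\|v_i\|^2$ for $v_i\in\operatorname{im}e_i$.

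We use induction on $|N|$. Suppose $N_1$ is a proper nontrivial $A$-invariant normal subgroup. On $M^{N_1}$ the bound follows from (C1) and the result for $N/N_1$. On the orthogonal complement it follows from $e_{C_N(D)}\le e_{C_{N_1}(D)}$ and the result for $N_1$. So we may assume that there is no such $N_1$.

If some $D$ centralizes $N$, then one term of the sum is zero and we are done. This covers abelian $N$, since a noncyclic abelian group has no faithful irreducible module.

We may thus assume (2). We may also assume that $M=\bigotimes_{a\in V}M_a$ is irreducible. Choose $c\in V$ with $M_c$ nontrivial, and let $d=\dim M_c\ge2$. By Schur's lemma, averaging an operator on $M_c$ over conjugation by $L$ gives the scalar equal to its trace divided by $d$.

**Case 1: $Z=1$.** Let $D\neq D'$ have order $p$, and put $\ell=c+D$ and $\ell'=c+D'$. Set $e=e_{L_\ell}$ and $e'=e_{L_{\ell'}}$, so that $e_{C_N(D)}\le e$ and $e_{C_N(D')}\le e'$.

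Let $\chi$ be the character of $M_c$. Averaging over $L_\ell$ gives $e\,x_c\,e=(\chi(x)/d)\,e$. The element $x_{\ell'\setminus c}$ commutes with $e$. Hence
$$ee'e=\frac1{d^2}\,e\cdot\frac d{|L|}\sum_{x\in L}\chi(x)\,x_{\ell'\setminus c}.$$
The last factor is an isotypic projection, so $\|ee'\|\le1/d\le1/2$. By (5), the sum in the theorem has norm at most $1+p/2\le p$.

**Case 2: $Z=\langle\sigma\rangle$ has order $p$.** Now $V=\mathbb F_p$. The centralizers of the subgroups $D\ne Z$ are the groups $\Delta_j(L)$ for $j\in\mathbb F_p$, where
$$\Delta_j(x)=(\sigma^{ja}(x))_{a\in V}.$$
We claim that
$$|\langle v,w\rangle|\le\frac{p-2}{p-1} \tag{6}$$
whenever $i\neq j$ and $v,w$ are unit vectors fixed by $\Delta_i(L)$ and $\Delta_j(L)$ respectively. By (5), these $p$ projections then have a sum of norm at most $p-1$. Adding $e_{C_N(Z)}$ gives the theorem.

To prove (6), use Lemma 5.2. Decompose $M$ orthogonally as $M^{U^V}\oplus\bigoplus_kW_k$, where $W_k$ is the orthogonal complement of $M^{U_k^V}$ in $M^{U_{k+1}^V}$. All the summands are $(UT)^V$-invariant. Write $v=v_*+\sum v_k$ and $w=w_*+\sum w_k$ accordingly.

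*The components in $W_k$.* The group $(U_k/U_{k+1})^V=\mathbb F^V$ acts on $W_k$ without nonzero fixed vectors. Fix a nontrivial Galois-invariant additive character $\lambda$ of $\mathbb F$. Then $W_k$ is the orthogonal sum of the weight spaces for the characters $u\mapsto\lambda(\sum_a\theta_au_a)$, with $0\ne\theta\in\mathbb F^V$.

Such a character is trivial on $\Delta_j(\mathbb F)$ exactly when $\theta$ lies in
$$\Theta_j=\Big\{\theta:\sum_a\sigma^{-ja}(\theta_a)=0\Big\}.$$
So the weight components $v_\theta$ of $v_k$ vanish outside $\Theta_i$, and the components $w_\theta$ of $w_k$ vanish outside $\Theta_j$.

Since $v_k$ is fixed by $\Delta_i(T)$, the norm $\|v_\theta\|$ is invariant under
$$\theta\mapsto s\cdot\theta=(\sigma^{ia}(s)\theta_a)_a,\qquad s\in\alpha(T).$$
For fixed $\theta\neq0$, the condition $s\cdot\theta\in\Theta_j$ reads
$$\sum_a\sigma^{-ja}(\theta_a)\,\sigma^{(i-j)a}(s)=0 .$$
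The automorphisms $\sigma^{(i-j)a}$ are distinct, hence linearly independent. So this equation defines a proper $\mathbb F_0$-subspace of $\mathbb F$. Since $\alpha(T)$ maps onto $\mathbb F^\times/\mathbb F_0^\times$, the proportion of $s\in\alpha(T)$ satisfying it is at most $(q^{p-1}-1)/(q^p-1)$, where $q=|\mathbb F_0|$. This is at most $\rho$, where
$$\rho=\tfrac12\ \text{ if } p\ge5,\qquad\rho=\tfrac37\ \text{ if }p=3 .$$

Averaging over $s$ gives $\sum_{\theta\in\Theta_j}\|v_\theta\|^2\le\rho\|v_k\|^2$. By symmetry, $\sum_{\theta\in\Theta_i}\|w_\theta\|^2\le\rho\|w_k\|^2$. Only weights in $\Theta_i\cap\Theta_j$ contribute to $\langle v_k,w_k\rangle$, so Cauchy–Schwarz gives
$$|\langle v_k,w_k\rangle|\le\rho\,\|v_k\|\,\|w_k\| .$$

*The components in $M^{U^V}$.* Let $P$ be the projection onto the $U$-fixed vectors in the tensor factor $M_c$, and put $\varepsilon=\dim M_c^U/d$. Averaging $P$ over conjugation by $\Delta_i(L)$ gives $\|v_*\|^2\le\langle Pv,v\rangle=\varepsilon$. Likewise $\|w_*\|^2\le\varepsilon$.

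Combining the two estimates with Cauchy–Schwarz,
$$|\langle v,w\rangle|\le\rho+(1-\rho)\|v_*\|\|w_*\|\le\rho+(1-\rho)\varepsilon .$$

Two conjugates of $U$ generate $L$, so their fixed spaces in $M_c$ meet trivially. Thus $\varepsilon\le1/2$. For $p\ge5$ the bound is therefore at most $3/4\le(p-2)/(p-1)$.

For $p=3$, $L$ is a Suzuki group and $|U|\ge64$. If $M_c^U\neq0$, then $M_c$ is a nontrivial constituent of a representation induced from a linear character of the Borel subgroup. Such a constituent has degree $|U|$ or $|U|+1$ [Su]. Its $U$-fixed space has dimension at most $2$, since $U$ has two orbits on the cosets of the Borel subgroup. So $\varepsilon\le1/32$, and the bound is at most $25/56<1/2$. This proves (6). ∎

## 6. Rational homology

### Proof of Theorem B

By (1) it suffices to prove the vanishing statement. By induction on $r$ and Lemma 2.2, we need only show that $\tilde H^{r-2}(X;\mathbb R)=0$ for $r\geq2$. We use Garland's method [Ga] in the form involving angles between subspaces [DJ], [Ka], [GO], and include the argument.

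Let $\mathcal H$ be the Euclidean space of real functions on the maximal chains $E_1<\dots<E_r$ of $X$. Let $\mathcal H_i$ consist of the functions that depend only on the chain with $E_i$ deleted. Define $\mathcal H_{ij}$ in the same way by deleting both $E_i$ and $E_j$.

After adjusting signs, the top of the augmented cochain complex is
$$\bigoplus_{i<j}\mathcal H_{ij}\longrightarrow\bigoplus_i\mathcal H_i\longrightarrow\mathcal H .$$
The second map is summation. The first sends $h\in\mathcal H_{ij}$ to $h$ in position $i$ and $-h$ in position $j$.

Represent a cohomology class by a cocycle $(f_i)$ orthogonal to the coboundaries. Then $\sum f_i=0$, and $f_i$ and $f_j$ have the same orthogonal projection to $\mathcal H_{ij}$. Subtract this projection from both, obtaining $f_i'$ and $f_j'$. Then
$$\langle f_i,f_j\rangle\ge\langle f_i',f_j'\rangle .$$
Both $f_i'$ and $f_j'$ have mean zero on each *residue*, meaning each set of maximal chains that agree outside positions $i$ and $j$.

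We now find constants $c_{ij}$ such that $|\langle f'_i,f'_j\rangle|\le c_{ij}\|f'_i\|\|f'_j\|$ on every residue, and hence globally. Put $E_0=1$.

- If $j\geq i+2$, then $E_i$ and $E_j$ vary independently. So $c_{ij}=0$.
- If $j=i+1<r$, the residue is the set of flags of the projective plane $E_{i+2}/E_{i-1}$. The incidence matrix has nontrivial singular value $\sqrt p$, and the valency is $p+1$. So $c_{i,i+1}=\sqrt p/(p+1)$.
- If $(i,j)=(r-1,r)$, then by (1) the residue is the set of maximal chains of some $X(A',N')$ with $m(A')=2$. These chains correspond to the pairs $(nC_{N'}(A'),D)$ with $D\le A'$ of order $p$.

In the last case, regard $f'_{r-1}$ as a function $f$ of mean zero on $N'$. Regard $f'_r$ as a family $(h_D)$ of functions on $N'$, with $h_D$ right $C_{N'}(D)$-invariant. Apply Theorem 5.1 to the mean-zero part of the right regular representation. It gives
$$\Big|\sum_D\langle f,h_D\rangle\Big|=\Big|\sum_D\langle e_{C_{N'}(D)}f,h_D\rangle\Big|\le\sqrt p\,\|f\|\Big(\sum_D\|h_D\|^2\Big)^{1/2}.$$
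In the same normalization, $f'_{r-1}$ has norm $\sqrt{p+1}\,\|f\|$ on the residue. So $c_{r-1,r}=\sqrt{p/(p+1)}$.

Put $x_i=\|f_i\|$. Then
$$\begin{aligned}
0=\Big\|\sum_i f_i\Big\|^2&\ge\sum_{i=1}^rx_i^2-2\sum_{i=1}^{r-1}c_{i,i+1}x_ix_{i+1}\\
&=\frac{x_1^2}{p+1}+\sum_{i=1}^{r-2}\frac{(\sqrt p\,x_i-x_{i+1})^2}{p+1}+\Big(\sqrt{\tfrac p{p+1}}\;x_{r-1}-x_r\Big)^2 .
\end{aligned}$$
Hence $x_1=x_2=\dots=x_r=0$, and the class is zero. ∎

### Proof of Corollary E

For $y\in Y$, let $X_y=\mathcal A_p(NE)$ be the preimage of $Y_{\le y}$. As in [PW], $\mathcal A_p(G)$ is homotopy equivalent to $\operatorname{hocolim}_{y\in Y}X_y$.

By Theorem B, $\tilde H_*(X_y;\mathbb Q)$ is concentrated in the top degree $m(y)-1$. Its dimension is $b(y)$, by the Euler characteristic and the Möbius function $\mu(1,B)=(-1)^{m(B)}p^{\binom{m(B)}2}$.

Choose a projection from the top chains of $X_y$ onto its reduced top cycles. Together with the augmentation, it defines a quasi-isomorphism
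$$C_*(X_y;\mathbb Q)\longrightarrow\mathbb Q\oplus\mathbb Q^{b(y)}[m(y)-1].$$
For $y<y'$ we have $\dim X_y<m(y')-1$. So these maps form a map of diagrams, where the transition maps on the right are the identity on $\mathbb Q$ and zero on the second summand.

The constant diagram contributes $H_*(Y;\mathbb Q)$ to the homotopy colimit. The summand supported at $y$ contributes $b(y)$ copies of $H_*(Y_{\ge y},Y_{>y};\mathbb Q)$, shifted up by $m(y)-1$. Since $Y_{\geq y}$ is a cone, the formula follows. ∎
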